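# Beating the Subgradient Method in Almost Linear Memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** The subgradient method and its restarted versions keep only a few vectors, but their cost is a power of the inverse accuracy or of an error-bound constant. Cutting-plane methods avoid this cost by storing a $d\times d$ matrix. We show that the matrix need not be stored. There is an absolute constant $C$ such that, for all fixed $K$ and $\alpha>0$, a randomized restarted method minimizes every bounded convex function on the $d$-dimensional unit ball to accuracy $d^{-K}$ with $d^C$ function evaluations and $d^{1+\alpha}$ bits of memory. No smoothness, growth condition or algebraic structure is assumed. At this accuracy the subgradient method needs $d^{2K}$ iterations, and with a separation oracle alone the exponent provably grows with $K$. At each restart, our method replaces its preconditioner by a few vectors from which the preconditioner can be recomputed through the oracle.

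## 1. Introduction

We study the problem
$$f_*:=\min_{w\in\Omega}f(w),\tag{1}$$
where $\Omega$ is the Euclidean unit ball of $\mathbb R^d$ and $f$ is a convex function given by an oracle. For Lipschitz $f$, the subgradient (SG) method finds an $\epsilon$-optimal point in $O(1/\epsilon^2)$ iterations. The restarted subgradient (RSG) method of Yang and Lin (2015) is faster when $f$ has a local error bound, but it pays the square of the error-bound constant. Both methods store $O(1)$ vectors. Cutting-plane methods need only $\widetilde O(d\log(1/\epsilon))$ queries on every convex function, but they store about $d^2$ numbers.

Woodworth and Srebro (2019) asked whether polynomially many queries and nearly linear memory are possible together. At accuracy $\epsilon=d^{-K}$, the question is whether the exponent of a low-memory method must grow with $K$. We show that it need not.

**Theorem 1.** *There is an absolute constant $C$ with the following property. For all $K\ge1$, $\alpha>0$ and $d\ge d_0(K,\alpha)$, there is a randomized algorithm that, for every continuous convex $f:\Omega\to[-1,1]$, returns $w$ with $f(w)-f_*\le d^{-K}$ with probability at least $2/3$. It evaluates $f$ at most $d^C$ times and keeps at most $d^{1+\alpha}$ bits between evaluations.*

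The main consequences are as follows.

- For general non-smooth problems, the $d^{2K}$ queries of SG drop to $d^C$, with almost the same memory.
- For sharp problems with polynomial condition number, the method converges linearly at a rate that does not depend on the condition number (Corollary 16).
- Submodular functions with polynomially bounded integer values can be minimized with $d^{C+1}$ queries and $d^{1+\alpha}$ bits (Corollary 17).

The theorem has limits. The algorithm is randomized, $K$ is fixed as $d$ grows, the memory is $d^{1+\alpha}$ rather than $d\,\mathrm{polylog}\,d$, and $C$ is very large.

The proof rests on one idea: a query point is a pointer to the oracle's answer, and a few stored vectors span many query points. We first find polylogarithmically many low-dimensional spheres on which the average Hessian of the gauge of a level set is well conditioned. We then show how to read that Hessian without a preconditioner, although the function may be rough at every scale.

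Section 2 reviews related work and Section 3 collects preliminaries. Section 4 gives the method. Sections 5 and 6 carry out the two steps above. Section 7 has consequences and comparisons, and Section 8 concludes.

## 2. Related Work

Marsden et al. (2022) proved the first memory–query tradeoff for convex optimization. It was strengthened by Blanchard et al. (2023a), Chen and Peng (2023) and Menart et al. (2026). These lower bounds are below $d^2$ queries. For the feasibility problem, in which only separating hyperplanes are returned, Blanchard (2024) proved lower bounds polynomial in $1/\epsilon$. Yu and Blanchard (2026) treated exponentially small $\epsilon$.

On the algorithmic side, Blanchard et al. (2023b) gave a recursive cutting-plane method with $d^{1+\alpha}\log(1/\epsilon)$ bits and $(d\log(1/\epsilon))^{O(d^{1-\alpha})}$ queries. It improves on SG only for exponentially small $\epsilon$. We know of no published method with $d^{2-\Omega(1)}$ bits that reaches accuracy $d^{-K}$ with an exponent independent of $K$.

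Several of our tools come from elsewhere.

- The outer loop is a method of centers (Huard, 1967).
- Linear algebra in linear space by modular arithmetic was developed by Liu et al. (2025).
- Blanchard (2024) noted, as an obstacle to lower bounds, that a subspace of logarithmic dimension can meet all faces of a cube.
- Klartag and Moshe (2026) draw a random linear map from a log-concave law adapted to a convex body, as we do in Section 5.
- Lemma 9 uses the maximal Gaussian measure position of Bobkov (2011), the (B)-theorem of Cordero-Erausquin et al. (2004), and an inequality of Klartag (2023).
- Lemmas 2 and 3 are in the spirit of the sampling theorem of Klartag and Regev (2011).
- Section 6 borrows from Marchaud's inequality for finite differences and from linearity testing (Blum et al., 1993).

## 3. Preliminaries

**Assumption 1.** The function $f:\Omega\to[-1,1]$ is continuous and convex, the oracle returns $f(w)$, and $\epsilon=d^{-K}$.

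As in Woodworth and Srebro (2019), we count queries and the bits kept between queries. Random bits are fresh and must be stored if they are to be reused.

We fix $K$ and a small $\alpha$, and let $d$ be large. Constants named $C,C_0,C_1$ and the exponent in $\mathrm{poly}(d)$ are absolute. Constants in $O(\cdot)$ and in polylog may depend on $K$ and $\alpha$. *Negligible* means $d^{-\omega(1)}$. *Small memory* means $d^{1+C\alpha}$ bits, which suffices because $\alpha$ is arbitrary. Set
$$k=\lceil\log^2d\rceil,\quad q=\lceil d^\alpha\rceil,\quad \nu=2^{-k},\quad L=Ck^4,\quad \tau=d^{-300},\quad r=d^{-1000}.$$

We write $D_uh(x)=h(x+u)-h(x)$, $|v|_M^2=v^\top Mv$ and $\mathcal E(M)=\{n:|n|_{M^{-1}}\le1\}$. A Gaussian vector or matrix has independent standard entries unless a covariance is given. The letter $\theta$ denotes a uniform unit vector, and $\gamma_\sigma$ is the density of $\mathcal N(0,\sigma^2I)$. A direct calculation gives
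$$\gamma_\sigma(x+v)\le e\,\gamma_{\sigma\sqrt{1+1/d}}(x)\qquad\text{for }|v|\le\sigma/\sqrt d.\tag{2}$$
The published results we use are stated in the appendix.

**Lemma 2.** *Let $Y$ be a Gaussian $d\times k$ matrix. Let $u$ be a random vector-valued function, independent of $Y$, with $|u|\le M$. For any centers $x_\theta$ and any $t>0$,*
$$\mathbb E\big|\mathbb E_\theta\, u(x_\theta+tY\theta)\big|^2\le\sup_{x,\ t/2\le\sigma\le t}\mathbb E|(u*\gamma_\sigma)(x)|^2+2M^2e^{-k/8}.$$

*Proof.* Expand the square with independent $\theta,\theta'$, and let $\rho=|\langle\theta,\theta'\rangle|$. We have $\rho>1/2$ with probability at most $2e^{-k/8}$. Otherwise write $Y\theta=\sqrt\rho\,\zeta+\sqrt{1-\rho}\,\xi$ and $Y\theta'=\pm\sqrt\rho\,\zeta+\sqrt{1-\rho}\,\xi'$ with independent Gaussians. Integrate out $\xi,\xi'$ and apply Cauchy–Schwarz. ∎

**Lemma 3.** *Let $W_1,\dots,W_n$ be $O(1)$ independent Gaussian $d\times q$ matrices. Let $h:(\mathbb R^d)^n\to[0,R]$ have Gaussian mean $\bar h$, where $1\le R\le d^{O(1)}$. Then*
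$$\mathbb E\big|\mathbb E_{\theta_1,\dots,\theta_n}h(W_1\theta_1,\dots,W_n\theta_n)-\bar h\big|\le d^{-\alpha/5}(\bar h+1/R).$$

*Proof.* We may assume $\bar h\ge1/(dR)$. Expand the second moment. Outside a negligible event, all $|\langle\theta_i,\theta_i'\rangle|$ are at most $\rho=\log d/\sqrt q$. Hypercontractivity then bounds the correlation by $\|h\|_{1+\rho}^2\le\bar h^2(R/\bar h)^{2\rho}$. So the variance is $O(\bar h^2\log^2d/\sqrt q)$. ∎

**Lemma 4.** *Let $A$ have $B$-bit entries, $B\ge\log d$, and let $2^{-B}I\preceq A\preceq2^BI$. Suppose a routine recomputes any entry of $A$. Then any entry of the Cholesky factor of $A$, or of its inverse, can be computed to $B$ bits with $\mathrm{poly}(d,B)$ calls and $O(dB)$ extra bits.*

*Proof.* These entries are ratios of minors, up to square roots of such ratios. Scale a submatrix to be integral. Modulo a prime $p>d$, the traces of its powers can be computed by matrix–vector products while storing $O(d)$ residues. Newton's identities then give its determinant modulo $p$. Chinese remaindering recovers the determinant, which has $O(dB)$ bits. ∎

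## 4. The Restarted Method and Its Complexity

Let $\mathcal S_c=\{w\in\Omega:f(w)\le c\}$. A pair $(z,T)$ is a *frame of ratio $R$* for $\mathcal S_c$ if
$$z+T\Omega\subseteq\mathcal S_c\subseteq z+RT\Omega.$$
For a minimizer $w_*$, the point $z-(w_*-z)/R$ then lies in $\mathcal S_c$. Hence
$$f(z)\le c-(c-f_*)/(R+1).\tag{3}$$

We store $z$ but not $T$. Instead we keep data from which any entry of $T$ can be recomputed, always with the same result, using $\mathrm{poly}(d)$ queries and small memory.

We will always have $c-f_*\ge\epsilon/(40d)$. So $\mathcal S_c$ contains a ball of radius $\epsilon/(80d)$, and in a frame of ratio $8d$ the singular values of $T$ lie in $[d^{-K-3},1]$.

The gauge $g(x)=\inf\{t>0:z+Tx/t\in\mathcal S_c\}$ is convex and satisfies $|x|/R\le g(x)\le|x|$. It is therefore 1-Lipschitz, and bisection evaluates it to any precision. For $g_\sigma=g*\gamma_\sigma$ and Gaussian $\xi$,
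$$\nabla g_\sigma(x)=\mathbb E\,\frac{D_{\sigma\xi}g(x)}{\sigma}\,\xi,\qquad\nabla^2g_\sigma(x)=\mathbb E\,\frac{D_{\sigma\xi}g(x)}{\sigma^2}\,(\xi\xi^\top-I).\tag{4}$$
So gradients and Hessian–vector products of $g_\sigma$ can be estimated by averaging. By Proposition A.4, we can sample the strongly log-concave laws used below to Wasserstein error $1/\mathrm{poly}(d)$, with $\mathrm{poly}(d)$ queries and small memory.

**Lemma 5.** *Given a frame of ratio $\mathrm{poly}(d)$, we can obtain a frame of ratio $8d$ with probability $1-d^{-4}$. Its routine calls the old one.*

*Proof.* By Proposition A.6, it suffices to know the mean and covariance of the body $\{g\le1\}$ to entrywise error $1/\mathrm{poly}(d)$, and to apply Lemma 4. The first two moments of the density proportional to $e^{-g}$ are those of the body multiplied by $d+1$ and $(d+1)(d+2)$. Replacing $g$ by $g_\sigma+\sigma|x|^2$, with $\sigma=1/\mathrm{poly}(d)$, changes them by as little as we need.

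Thus each entry can be estimated by sampling, with failure probability $d^{-7}$, by a small-memory program that reads its random bits once. Run all these programs on the output of Nisan's generator, with one stored seed. A union bound finishes the proof. ∎

Lemma 5 cannot simply be iterated, because the calls would nest. The next proposition, proved in Sections 5 and 6, removes the nesting.

**Proposition 6.** *Given a frame $(z,T)$ of ratio $8d$, we can construct, with probability $1-d^{-3}$, a matrix $\widehat A$ with*
$$d^{-C}I\preceq T^\top\widehat AT\preceq d^CI.$$
*Its entries can be recomputed without access to $T$. Construction and recomputation use $\mathrm{poly}(d)$ queries and small memory.*

**Algorithm 1.** Start with $c=2$ and $(z,T)=(0,I)$. Repeat the following steps.

1. Replace $(z,T)$ by a frame of ratio $8d$ (Lemma 5).
2. If $c-f(z)\le\epsilon/(9d)$, output $z$.
3. Construct $\widehat A$. Replace $T$ by $\frac12d^{-C/2}$ times the inverse transposed Cholesky factor of $\widehat A$, and discard all older data.
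4. Set $c$ to $(c+f(z))/2$, rounded, and set $T\leftarrow T/3$.

*Proof of Theorem 1.* After Step 3 the frame has ratio at most $32d^{C+1}$. After Step 4 the ratio is at most three times larger, since $z+(\mathcal S_c-z)/3$ lies in the new level set. These bounds do not depend on the stage. Calls are nested only to an absolute depth, so each stage takes $\mathrm{poly}(d)$ queries and small memory.

By (3), the output is $\epsilon$-optimal. If we do not stop, the gap $c-f_*$ stays above $\epsilon/(40d)$ and shrinks by a factor $1-1/(20d)$. There are therefore $O(d\log d)$ stages, and each fails with probability at most $2d^{-3}$. ∎

From now on we work in the coordinates of a frame of ratio $8d$, so $|x|/(8d)\le g(x)\le|x|$.

## 5. A Few Spheres See the Whole Hessian

For $Y\in\mathbb R^{d\times k}$, let $H(Y)=\mathbb E_\theta\nabla^2g_r(Y\theta)$. Note that $0\preceq\nabla^2g_r\preceq I/r$.

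**Theorem 7.** *With $\mathrm{poly}(d)$ queries and small memory, we can draw $J=\mathrm{polylog}(d)$ matrices such that, with probability $1-d^{-5}$,*
$$\bar H:=\frac1J\sum_jH(Y_j)\succeq d^{-204}I.$$
*Each has the form $Y_j=Y_j^\circ+\tau Z_j$, with $Z_j$ Gaussian and independent of $Y_j^\circ$.*

Let $\Phi(Y)=k\,\mathbb E_\theta[g_r(Y\theta)-g_r(0)]$. This function is convex, even, nonnegative, and invariant under rotations of $\mathbb R^k$. For $B\succ0$ define
$$\mu_B(dY)\propto e^{-\Phi(Y)-\frac12\operatorname{tr}Y^\top BY}dY,\qquad P(B)=-\tfrac1k\log\mathbb E\,e^{-\Phi(B^{-1/2}Z)},$$
where $Z$ is Gaussian. By Anderson's inequality, $P$ is nonincreasing in $B$.

Let $\Sigma$ be the covariance of one column under $\mu_B$, and put
$$N=I-B^{1/2}\Sigma B^{1/2}\succeq0,\qquad V=\operatorname{tr}N,\qquad\Gamma=\tilde H(I+\tilde H)^{-1},$$
where $\tilde H=B^{-1/2}H(Y)B^{-1/2}$. Informally, $V$ counts the directions in which $g$ confines $Y$, and $\operatorname{tr}\Gamma$ counts the directions seen by $H(Y)$.

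### 5.1 Confinement implies rank

**Lemma 8.** *If $B\succeq d^{-203}I$ and $Y\sim\mu_B$, then, up to negligible additive errors,*
$$V\le2L\,\mathbb E\operatorname{tr}\Gamma\qquad\text{and}\qquad\mathbb E\Gamma\preceq LN.$$

*Proof.* Let $e\in\mathbb R^k$ be an independent uniform unit vector, and put $y=Ye$ and $F(\theta)=\nabla^2g_r(Y\theta)$. Given $e$ and $Y(I-ee^\top)$, the vector $y$ has an even log-concave density. The Hessian of its potential is $B+W$, where $W=k\,\mathbb E_\theta[\langle\theta,e\rangle^2F(\theta)]$.

*Step 1: $W\succeq H(Y)/L-\eta I$ outside a negligible event, with $\eta$ negligible.* Fix $Y$ and let $F_e(t)=\mathbb E[F\mid\langle\theta,e\rangle=t]$. This is the projection of $F$ onto the functions zonal about $e$. On average over $e$, it retains a fraction $1/n_j$ of the squared norm of the degree-$j$ harmonic part, where $n_j$ is the dimension of that space of harmonics. For $j\ge k$ we have $n_j\ge2^k$. So, outside a negligible event, $F_e$ is within a negligible $\eta$ in $L^2$ of a polynomial of degree less than $k$.

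Fix a unit vector $v$. Let $h=v^\top F_ev\ge0$, and let $p$ be its polynomial approximant. On $|t|\le k^{-1/2}$, the density of $t$ is of order $\sqrt k$. Nikolskii's inequality gives $|p|\le Ck^2(\mathbb Eh+\eta)$ there. Hence
$$\mathbb E\big[h\,1_{|t|\le a/\sqrt k}\big]\le\tfrac12\mathbb Eh+2\eta\qquad\text{for }a=1/(Ck^2).$$
Therefore $k\,\mathbb E[t^2h]\ge a^2(\frac12\mathbb Eh-2\eta)$, which proves Step 1.

*Step 2.* By Brascamp–Lieb, the conditional covariance of $y$ is at most the conditional mean of $(B+W)^{-1}$. Since $(I+\tilde H/L)^{-1}\preceq I-\Gamma/L$, Step 1 gives the second claim.

*Step 3.* Let $H^e$ be the mean of $F$ over unit vectors orthogonal to $e$. It is determined by $e$ and $Y(I-ee^\top)$. Put $h(\theta)=g_r(Y\theta)$. Exchanging the roles of $e$ and $\theta$ gives
$$\mathbb E_e[y^\top H^ey]=\mathbb E_\theta\frac{\Delta h-\partial_{\rm rad}^2h}{k-1}=\mathbb E_\theta\,\partial_{\rm rad}h=\frac{\langle\nabla\Phi(Y),Y\rangle}k,$$
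because the spherical Laplacian has mean zero. Integration by parts shows that the last expression has mean $V$ under $\mu_B$. So, up to negligible errors,
$$V=\mathbb E[y^\top H^ey]\le\mathbb E\operatorname{tr}H^e(B+W)^{-1}\le2\,\mathbb E\operatorname{tr}H^e(B+H(Y)/L)^{-1}.$$
Finally $\mathbb E_eH^e=H(Y)$, so the right side is at most $2L\,\mathbb E\operatorname{tr}\Gamma$. ∎

### 5.2 Weak confinement grows under scaling

**Lemma 9.**
*(a) $P(\kappa B)$ is convex in $\log\kappa$, with derivative $-V/2$ at $\kappa=1$.*
*(b) Suppose $N$ has $n$ eigenvalues at least $\delta$. If $\kappa\ge3$ and $\delta\kappa^{1/20}\le1/2$, then $P(B/\kappa)\ge n\delta\kappa^{1/20}/4$.*

*Proof.* Let $\rho:\mathbb R^p\to(0,1]$ be smooth, even, log-concave and integrable. Put $\mathcal P(S)=-\log\mathbb E\rho(S\xi)$. Let $x$ have density proportional to $\rho(Sx)\gamma_1(x)$, with covariance $I-N_S$ and spectral gap $\lambda_1$.

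For symmetric $\Theta$, the first derivative of $\mathcal P(Se^{t\Theta})$ at $t=0$ is $\operatorname{tr}\Theta N_S$. By Proposition A.2, the second derivative is
$$2\,\mathbb E|\Theta x|^2-\operatorname{Var}(x^\top\Theta x)\ge2\,\frac{\lambda_1-1}{\lambda_1+1}\,\mathbb E|\Theta x|^2\ge0.$$
This proves (a). If $N_S=\eta I$ with $\eta\le1/2$, then $\lambda_1\ge1+\eta/2$, and the second derivative is at least $\eta\|\Theta\|_F^2/5$.

For $0<\eta\le1/2$, let $Q(\eta)=\max_S[\eta\log|\det S|-\mathcal P(S)]$. The maximum exists because $\rho$ decays exponentially. At a maximizer $N_S=\eta I$. So the maximizer is nondegenerate, unique up to rotation, and smooth in $\eta$. Differentiating the optimality condition gives $Q'=\log|\det S|$ and $Q''\le5p/\eta$.

If $N_I=\delta I$, then $Q(\delta)\le0$ and $Q'(\delta)=0$, so $Q(\eta)\le5p\eta\log(\eta/\delta)$. Taking $\eta=\delta\kappa^{1/20}$ gives
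$$\mathcal P(\sqrt\kappa I)\ge\tfrac12\eta p\log\kappa-Q(\eta)\ge\tfrac14\eta p\log\kappa.$$

To deduce (b), change coordinates so that $B=I$. Let $\Theta=\delta N^{-1}$ on the span of the $n$ eigenvectors, and $\Theta=0$ on its complement. For matrices $w$ with columns in that span, set
$$\rho(w)=\mathbb E\exp\big(-\Phi(\Theta^{1/2}w+(I-\Theta)^{1/2}Z)\big).$$
Here $p=nk$, and $\rho$ is log-concave by Prékopa's theorem. Each column of $w$ has tilted covariance $I-\Theta^{1/2}N\Theta^{1/2}=(1-\delta)I$, and distinct columns are uncorrelated by symmetry. Since $\kappa\Theta+I-\Theta\preceq\kappa I$, Anderson's inequality gives $kP(B/\kappa)\ge\mathcal P(\sqrt\kappa I)$. ∎

**Lemma 10.** *Let $B\succeq d^{-203}I$ and $P(B)\ge d^{-6}$. Suppose $P(\kappa B)\le\kappa^{-1/40}P(B)$ for all $\kappa\in2^{\mathbb Z}$. Then for $Y\sim\mu_B$,*
$$\mathbb EP(B+H(Y))\le(1-1/\mathrm{polylog}\,d)\,P(B).$$

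*Proof.* Lemma 9(a) and the hypothesis at $\kappa=2$ give $V\ge P(B)/40$.

Choose a power of two $\kappa$ with $\kappa^{1/40}$ of order $CL^2\log d$, and put $\delta=\kappa^{-1/20}/2$. For $t\le\delta$, Lemma 9(b) and the hypothesis at $1/\kappa$ show that $N$ has at most $160\kappa^{-1/40}V/t$ eigenvalues that are at least $t$. Integrate this bound over $d^{-20}\le t\le\delta$. It follows that the eigenvalues below $\delta$ sum to at most $V/(10L^2)$. Lemma 8 now gives
$$\mathbb E\operatorname{tr}N\Gamma\ge\delta V/(3L),\qquad\mathbb E\operatorname{tr}\Gamma^2\le2LV.$$

For $0\le t\le1$ we have $H(Y)\succeq tB^{1/2}\Gamma B^{1/2}$. Monotonicity of $P$, a Gaussian change of measure and Jensen's inequality give
$$\begin{aligned}P(B+H(Y))-P(B)&\le-\tfrac12\log\det(I+t\Gamma)+\tfrac t2\operatorname{tr}\Gamma(I-N)\\&\le-\tfrac t2\operatorname{tr}N\Gamma+\tfrac{t^2}4\operatorname{tr}\Gamma^2.\end{aligned}$$
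With $t=\delta/(6L^2)$, the expected decrease is at least $\delta^2V/(72L^3)$. ∎

### 5.3 Proof of Theorem 7

Let $\lambda=1/(500(8d)^2)$. We use three bounds:
$$P(B)\le\sqrt{\operatorname{tr}B^{-1}},\qquad P(B)\le1+\tfrac12\log\det(I+dB^{-1}),\qquad P(B)<1\Rightarrow B\succeq2\lambda I.$$
The first is Jensen's inequality. The second follows by changing measure to columns distributed as $\mathcal N(0,(B+dI)^{-1})$. For the third, let $v$ be a lowest unit eigenvector of $B$. Then $\Phi(Y)\ge\|Y^\top v\|_1/(16d)-k$, so $P(B)\ge-1-\log(16d\sqrt{\lambda_{\min}(B)})$.

Start from $Q=\lambda I$. In each iteration, draw $Y\sim\mu_{\kappa Q}$ for every power of two $\kappa\in[d^{-200},d^{200}]$, and add all the matrices $H(Y)/\kappa$ to $Q$. Consider the potential
$$\Pi(Q)=\sum_{\kappa\in2^{\mathbb Z}}\kappa^{1/40}P(\kappa Q).$$
By the first two bounds, $\Pi(\lambda I)\le d^3$, and the terms outside the range sum to at most $d^{-2}$. While $\Pi\ge1$, the largest term therefore lies in the range and is at least $\Pi/(C\log d)$. Lemma 10 applies to that term, and no other term increases.

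So after $\mathrm{polylog}(d)$ iterations, $\Pi<1$ with probability $1-d^{-10}$. Then $Q\succeq2\lambda I$, and hence $\sum_jH(Y_j)\succeq\lambda d^{-200}I$. This gives the bound on $\bar H$.

It remains to implement the sampling. We have $\Delta\Phi=k\operatorname{tr}H(Y)$, $\|\nabla\Phi\|_F\le\sqrt k$ and $\mathbb E\|BY\|_F^2\le k\operatorname{tr}B$. Integration by parts gives $\mathbb E\operatorname{tr}H(Y)\le1+\sqrt{\operatorname{tr}B}$. By induction, $\mathbb E\operatorname{tr}Q\le d^{201}$. So with probability $1-d^{-10}$, every $B$ used has trace at most $d^{500}$.

For such $B$, the log-density of $\mu_B$ has mean gradient norm at most $d^{251}$. Hence $\mu_B$ and $\mu_B*\gamma_\tau$ are within $d^{-10}$ in total variation. We represent $Q$ by the earlier $Y_j$, estimate gradients by (4), and sample $Y^\circ$ to Wasserstein error $\tau d^{-10}$. Then $Y^\circ+\tau Z$ is within $2d^{-10}$ of $\mu_B$ in total variation. Couple the two processes until they first differ. ∎

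## 6. Reading the Hessian without the Frame

Finite differences in the original coordinates are badly scaled, and roughness of $g$ can hide the Hessian from them. We will collect the directions of roughness in a matrix $A$, and then take finite differences with steps of covariance $A^{-1}$.

### 6.1 Bounding the Hessian

Let $U$ have $k$ independent columns $u_1,\dots,u_k$, uniform on the sphere of radius $r$. Define
$$G(x)=\min_{t\in\mathbb R^k}\ g(x+Ut)+\tfrac12|t|^2,\qquad\phi=\nabla G.$$
Then $G$ is convex and 1-Lipschitz, and $|G-g|\le kr^2$. Let $F$ be the density of the absolutely continuous part of $\nabla^2G$, scaled down wherever its trace exceeds $\Lambda_0=d^{2006}$. Write $\nabla^2G=F\,dx+\Upsilon$, so that $\Upsilon\succeq0$.

**Lemma 11.** *$\mathbb E(\operatorname{tr}\Upsilon*\gamma_\sigma)(z)$ is negligible, uniformly in $z$ and $\sigma\in[\tau/2,2\tau]$.*

*Proof.* The measure $\operatorname{tr}\Upsilon$ is the positive part of $\Delta G-\Lambda_0$. By lower semicontinuity we may assume that $g$ is smooth, with Hessian $H$.

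Let $u_0$ be one more random column, and put $m_I=\det(u_i^\top Hu_j)_{i,j\in I}$. The substitution $w=x+UU^\top\nabla g(x)$ has Jacobian $\mathcal J=\sum_{I\subseteq[k]}m_I$. By the Schur complement formula,
$$\mathcal J\cdot u_0^\top\nabla^2G(w)u_0=\sum_{I\subseteq[k]}m_{I\cup0}.$$
Therefore
$$\mathcal J\big(u_0^\top\nabla^2G\,u_0-kd^4\big)_+\le\sum_{|I|>k/2}m_{I\cup0}+\sum_{|I|\le k/2}\Big(m_{I\cup0}-d^4\sum_{j\in[k]\setminus I}m_{I\cup j}\Big)_+.$$

Given the columns in $I$, we have $m_{I\cup j}=u_j^\top Su_j$ for one matrix $S\succeq0$. For each $j$, independently, $d^4u_j^\top Su_j<r^2\|S\|$ has probability at most $1/d$. So each term of the last sum has mean at most $d^{-k/2}\,\mathbb Em_{I\cup0}$.

Also $\mathbb Em_I\le r^{2|I|}e_{|I|}(H)$, where $e_i$ is the $i$-th elementary symmetric function of the eigenvalues. Put $t=\tau/d$. Substituting $x\mapsto x+t\nabla g(x)$ and using (2) shows that $\det(I+tH)$ has Gaussian mean at most $e$. So $e_i(H)$ has Gaussian mean at most $e\,t^{-i}$.

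Since $kr^2/t\le1/d$, both sums have mean $O(d^{-k/2})$. The shift $w-x$ is absorbed by (2). Jensen's inequality in $u_0$ finishes the proof. ∎

### 6.2 Pointers and searches

**The base point.** With $j$ uniform and Gaussian $d\times k$ matrices $\Xi_t$, let
$$X=Y_j\theta_0+\sum_{t=1}^{q+1}\tau\nu^t\,\Xi_t\theta_t,$$
and let $X_t$ be the sum up to index $t$. The construction has at most $q$ rounds. It draws $\Xi_t$ in round $t$, and the unused matrices at the end. Probabilities are taken over all coins, including those not yet tossed, and over fresh $j$ and $\theta_t$. So a bound proved at one time remains true later.

Given the history, $X$ has a Gaussian component of scale at least $\tau\nu^{q+1}$. Every displacement below is shorter than this by a factor $\nu d^{O(1)}$. Let $u$ be a displacement determined by the history and by fresh variables. Then:

- **(S)** Replacing $X$ by $X+u$ changes its joint law with those variables negligibly.
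- **(H)** $D_u\phi(X)=\int_0^1F(X+tu)u\,dt+e$, where $\mathbb E|e|/|u|$ is negligible. The same holds at displaced points.

Property (H) follows from Lemma 11 and (2). It also holds at $X_t$ for displacements fixed before $\Xi_t$ is drawn. In particular, $|D_u\phi|\le2\Lambda_0|u|$ outside a negligible event. Put $\Lambda=d\Lambda_0$.

**The matrix $A$.** We maintain $A=T^\top T+\sum nn^\top$. Each $n$ is a secant $D_{tW\theta}\phi(x)/t$, where $W$ is stored and $x$ is some $X_{t'}$ plus a combination of columns of stored matrices. A *pointer* records these coefficients.

All matrices are stored after multiplication by $T$. In the original coordinates the first term of $A$ is the identity, so $A$ can be recomputed without $T$. We add $n$ only if $|n|\le\Lambda$ and $n\notin\mathcal E(A)$, which at least doubles $\det A$. So there are $O(d\log d)$ pointers, and
$$d^{-2K-6}I\preceq A\preceq d^2\Lambda^2I.$$

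**Searches.** A *search* produces a state in $O(1)$ steps.

- The root draws $X$ and Gaussian vectors $\xi,\zeta$. It aborts unless they pass a test.
- Each later step draws up to $d^5$ independent candidates, each consisting of a Gaussian vector and a label made of scalars and a unit vector. It appends the first candidate that passes a test, and aborts if there is none.

Tests may be randomized. The points determined by a state are $X$ plus linear images of its Gaussian vectors, with coefficients given by the labels. All tests and linear maps are fixed when the search is defined.

If a candidate passes with probability $\rho$, then passing candidates receive the weight
$$\omega(\rho)=\sum_{i<d^5}(1-\rho)^i,\qquad\frac1{2\max(\rho,d^{-5})}\le\omega(\rho)\le d^5.$$
So a search has density at most $R=d^{O(1)}$ with respect to its unconditioned inputs, and negligible events remain negligible. We take $R$ as large as needed. By (S), the law of a point of the state is, up to negligible error, $w$ times the law of $X$. Here $w\le R$ is the mean weight of the inputs leading to that point.

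Let $m$ be the probability that the root passes. Until Section 6.5 we assume $m\ge d^{-C_0}$, where $C_0$ is fixed there. An event is *rare* if the probability that the search completes and the event occurs is at most $d^{-c}m$, for some $c=c(K,\alpha)>0$. We can *make an event rare* if a procedure enlarges $A$ so that it is rare, for every search of a given bounded length.

**Lemma 12.**
*(a) Let $\rho_t\in[0,1]$ be functions of the state with $\mathbb E[\omega(\rho_t)\rho_{t+1}]\le d^{-c}m$ for all $t$. Then $\rho_n>d^{-5}$ is rare for $n=\lceil10/c\rceil$.*
*(b) Let $\mathcal B$ be a testable set of candidates that shrinks as $A$ grows. If $\mathcal B$ can be made rare, then so can the event that more than a $d^{-5}$ fraction of a state's candidates lie in $\mathcal B$.*

*Proof.* By Markov's inequality, $\rho_{t+1}\le d^{-c/2}\max(\rho_t,d^{-5})$ outside a rare event. This gives (a). For (b), extend the search by the test "lies in the current $\mathcal B$", make $\mathcal B$ rare for the extended search, and repeat $n$ times. The fractions $\rho_t$ satisfy the hypothesis of (a). ∎

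### 6.3 Collecting the roughness

**Lemma 13.** *Let $W$ be a stored Gaussian $d\times k$ matrix. Let a search determine a point $x$ and a label $(t,\theta)$, and put $n=D_{tW\theta}\phi(x)/t$. In $O(1)$ rounds we can make $n\notin\beta\mathcal E(A)$ rare, where $\beta=d^{C_0+2}$.*

*Proof.* Suppose $n\notin\mathcal E(M)$ is rare for some $M$ determined by the history. This holds at first for $M=\Lambda^2I$. We show that after one more round, number $i$, it holds for $\beta A+d^{-2}M$. Since $A\succeq d^{-2K-6}I$, repeating this $O(1)$ times proves the lemma.

Draw and store one Gaussian $d\times q$ matrix $W_l$ for each Gaussian vector of the search, together with its linear images. In the *restricted search*, each draw of that vector is replaced by $W_l\theta$ with a fresh $\theta$. Run the restricted search $d^{2C_0+10}$ times with $X_i$ in place of $X$. Add every $n$ that qualifies; it has a pointer.

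*First comparison.* With base point $X$, the restricted and true laws of $(x,t,\theta)$ differ by $O(d^{-\alpha/5}m)$ in expected total variation.

To see this, let $\rho'$ and $\rho$ be the restricted and true pass probabilities at one step. Replacing the weight $\omega(\rho')$ by $\omega(\rho)$ costs
$$\rho'|\omega(\rho')-\omega(\rho)|\le2|\rho'-\rho|\,\omega(\rho),$$
because $\rho\,\omega(\rho)$ is concave and vanishes at $0$. By Lemma 3 this has mean $O(d^{-\alpha/5})$. Make the replacement at every step. By (S), the density at $(x,t,\theta)$ then has the form $\mathbb E\,h(W_1\theta_1,W_2\theta_2,\dots)$, and the true density is the Gaussian mean of the same $h\le R$. Apply Lemma 3 again and integrate.

*Second comparison.* Let $\bar n=n$ if $n\in\mathcal E(M)$ and $|n|\le\Lambda$, and let $\bar n=0$ otherwise. Let $u(x')$ be the mean of $M^{-1/2}\bar n\bar n^\top M^{-1/2}$ in the restricted search with base point $x'$. It is bounded and independent of $\Xi_i$. Apply Lemma 2 to $u-u*\gamma_\sigma$, where $\sigma$ is the scale of $X-X_i$. It shows that the means of $u$ at $X_i$ and at $X$ differ negligibly.

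*Conclusion.* The probability that a run adds a vector is nonincreasing during the round. Its final value therefore has mean $O(d\log d)/d^{2C_0+10}$. So outside an event of probability $m/d$, the restricted search with base point $X$ satisfies
$$\mathbb E[\bar n\bar n^\top\mid\text{history}]\preceq A+d^{-C_0-4}M.$$
By Markov's inequality, $\bar n\notin\mathcal E(\beta A+d^{-2}M)$ has probability at most $d/\beta\le m/d$. The first comparison transfers this to the true search. ∎

We next pass from stored directions to the direction $\xi$ of the root. Put
$$a_\sigma(x)=D_{\sigma\xi}\phi(x)/\sigma,\qquad s_j=\tau\nu^{q+2+j},\qquad M_j=d^{10}\beta^2A+4\Lambda^2d^{-2j}I.$$
Fix $j_*=O(1)$ with $4\Lambda^2d^{-2j_*}\le d^{-2K-6}$, and let $s=\nu^2s_{j_*}$.

**Lemma 14.** *Let $j\le j_*$. Let a search determine $x$ and $\sigma\in[s,s_j]$, with $\sigma/s$ a power of two. In $O(1)$ rounds we can make $a_\sigma(x)-a_{s_j}(x)\notin\mathcal E(M_j)$ rare.*

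*Proof.* The case $j=0$ follows from (H). Assume the claim for $j$. We have
$$a_\sigma(x)-a_{2\sigma}(x)=\tfrac12\big(a_\sigma(x)-a_\sigma(x+u)\big),\qquad u=\sigma\xi.$$
There are $O(k)$ dyadic scales in $[s,s_{j+1}]$. So it suffices to show, for a uniformly random such scale and $a=a_\sigma$, that $a(x+u)-a(x)\in O(1/d)\,\mathcal E(M_{j+1})$ outside a rare event. Put $t=d^4\sigma$.

Apply Lemma 12(b) and the induction hypothesis to the points $x+iu+tz$, with $i\in\{0,1\}$ and $z$ Gaussian. Let $M$ be the resulting $M_j$. By (H), $a_{s_j}$ varies negligibly over these points. So, for all but rare states,
$$a(x+iu+tz)-a_{s_j}(x)\in2\mathcal E(M)$$
except with probability $O(d^{-5})$ over $z$. Let $\bar a(v)=a(x+v)-a_{s_j}(x)$ when this lies in $2\mathcal E(M)$, and let $\bar a(v)=0$ otherwise.

Now draw and store a Gaussian $d\times k$ matrix $W$. The function $v\mapsto\bar a(u+v)-\bar a(v)$ is independent of $W$. Its convolution with a Gaussian of scale about $t$ has $M^{-1}$-norm $O(|u|/t)$. By Lemma 2 and Markov's inequality, two things hold outside a rare event:

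- $\mathbb E_\theta[\bar a(u+tW\theta)-\bar a(tW\theta)]\in O(d^{-3})\,\mathcal E(M)$;
- the truncation in $\bar a$ affects only an $O(d^{-4})$ fraction of $\theta$.

Finally, apply Lemmas 12(b) and 13 to $n_i=D_{tW\theta}\phi(x+iu)/t$ for $i\in\{0,1,2\}$. For all but rare states, all three vectors lie in $\beta\mathcal E(A)$ except for an $O(d^{-5})$ fraction of $\theta$. Differences commute, so
$$a(x+iu+tW\theta)-a(x+iu)=d^4(n_{i+1}-n_i).$$
Average over the unexceptional $\theta$. This gives
$$a(x+u)-a(x)\in4d^4\beta\,\mathcal E(A)+O(d^{-3})\,\mathcal E(M)\subseteq O(1/d)\,\mathcal E(M_{j+1}).\qquad∎$$

### 6.4 Long steps

Let $z_0=\nu s_{j_*}\zeta$, and for fixed $(\xi,\zeta)$ define
$$\psi(x)=D_{s\xi}D_{z_0}G(x)/s.$$
Then $\nabla\psi(x)=a_s(x+z_0)-a_s(x)$. By Lemma 14 and (H), we can make $\nabla\psi(x)\notin d^6\beta\,\mathcal E(A)$ rare.

This controls $\psi$ along infinitesimal steps. A long step may cross thin layers that random points never meet, and the next lemma finds them. Fix $i_*=O(1)$ with $d^{i_*}\ge\Lambda d^{2K+10}$.

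**Lemma 15.** *For each $i\le i_*$ there is $\beta_i=d^6\beta\,\mathrm{polylog}(d)$ with the following property. For any search and any $\ell$ with $sd^{-O(1)}\le\ell\le sd^{i-i_*}$, we can make*
$$|\psi(x+\ell b)-\psi(x)|>\beta_i\ell$$
*rare in $O(d^{i\alpha/(2i_*)})$ rounds. Here $b\sim\mathcal N(0,A^{-1})$ is fresh, and $A$ is the matrix at the end of the procedure.*

We need two facts. Let $b\sim\mathcal N(0,\Sigma')$ with $L^2\Sigma'\preceq\Sigma$. Consider at most $\nu^{-4}$ functions that are $O(\sqrt{\log d})$-Lipschitz in the norm $|\cdot|_{\Sigma^{-1}}$. By (S), $X+tb$ is essentially independent of $b$. The derivative of each function along the segment is therefore Gaussian with variance $O(\log d/L^2)$. So, outside a negligible event, each function changes by at most $1/10$ between $X$ and $X+b$. The following then hold outside a negligible event, also at the points of a search.

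**(F1)** Let $u$ be an average of functions $w*\mathcal N(0,\Sigma_l)$, with $0\le w\le R$ and $\Sigma_l\succeq\Sigma$. Then $u+1/R$ changes by a factor of at most 2. Indeed, $\log(u+1/R)$ is $O(\sqrt{\log R})$-Lipschitz.

**(F2)** Let $a\ge sd^{-O(1)}$. Call $x$ *quiet* if $|\psi(x+v)-\psi(x)|\le a$ with probability at least $0.9$ over $v\sim\mathcal N(0,\Sigma)$. If $X$ and $X+b$ are both quiet, then $|\psi(X+b)-\psi(X)|\le3a$.

To prove (F2), use the 1-Lipschitz functions $x\mapsto\Pr(|\psi(x+v)-y|\le1.1a)$, with $y$ in a grid of mesh $a/10$. By (H), only $\nu^{-4}$ values of $y$ matter. For $y$ nearest to $\psi(X)$, the function is at least $0.9$ at $X$ and hence at least $0.8$ at $X+b$. That event must meet the event that makes $X+b$ quiet.

*Proof of Lemma 15.* For $i=0$, property (H) gives
$$|\psi(x+\ell b)-\psi(x)-\ell\langle\nabla\psi(x),b\rangle|=O(\Lambda_0\ell^2|b|^2/s)\le\ell$$
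outside a negligible event. The claim follows from the bound on $\nabla\psi$.

Assume the claim for $i$, and let $\ell\le sd^{i+1-i_*}$. Put $h_t=\ell/(dL^{t+1})$, and let $n=O(1)$ be large enough for Lemma 12(a) below. Let $\mathcal R$ be an evenly spaced grid from $\ell/d$ to $\ell$, with mesh between $h_{n+1}/2$ and $h_{n+1}$. Then $|\mathcal R|\le d^2$.

We run a uniformly random number of phases between $1$ and $J'=\lceil d^{\alpha/(2i_*)}\rceil$. Let $\Sigma$ and $\Sigma'$ be the values of $A^{-1}$ at the start and end of a phase. The *zone* of a state is the law of $x+\varrho v$, with $\varrho$ uniform in $\mathcal R$ and $v\sim\mathcal N(0,\Sigma)$.

*Step 1: one phase.* For $t=0,\dots,n$, using the value of $A$ at that time, define
$$f_t(x')=\Pr_{b\sim\mathcal N(0,A^{-1})}\big(|\psi(x'+h_tb)-\psi(x')|>3^t\beta_ih_0\big),\qquad\mathcal B_t=\{f_t>0.1\}.$$
Let $\rho_t$ be the mean of $f_t$ over the zone. To pass from $t$ to $t+1$, extend the search by a candidate from the zone, tested with one fresh $b$. Apply the induction hypothesis to the extended search at scale $h_{t+1}$.

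Let $u$ be the density, relative to $X$, of a zone point weighted by $\omega(\rho_t)$. The induction hypothesis gives $\mathbb E[uf_tf_{t+1}]\le d^{-c}m$.

By (F2), a step counted by $f_{t+1}$ has an endpoint in $\mathcal B_t$. By (S), the symmetry of $b$ and (F1), we may exchange the endpoints at the cost of a factor 2. Since $1_{\mathcal B_t}\le10f_t$,
$$\mathbb E[\omega(\rho_t)\rho_{t+1}]=\mathbb E[uf_{t+1}]\le31d^{-c}m.$$
By Lemma 12(a), for all but rare states, $\mathcal B_n$ occupies at most a $10d^{-5}$ fraction of the zone. We end the phase by applying the induction hypothesis to the original search at scale $\ell/d$.

*Step 2: the zones stabilize.* Fix $\varrho\in\mathcal R$, and let $w$ be the density of $x$. Put $u=w*\mathcal N(0,\varrho^2\Sigma)$ and $u'=w*\mathcal N(0,\varrho^2\Sigma')$. Then $u(X)=\mathbb E_zu'(X+z)$ for $z\sim\mathcal N(0,\varrho^2(\Sigma-\Sigma'))$.

By (S), the entropy increments $\mathbb E[u'\log u'-u\log u]$ telescope over the phases, with total $O(m\log R)$. So for the last phase, which is uniformly random, Pinsker's inequality gives
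$$\mathbb E|u'(X+z)-u(X)|\le\eta:=O\big(m\sqrt{\log R/J'}\big).$$
Comparing two independent copies of $z$ gives $\mathbb E|u'(X+\sqrt2z)-u'(X)|\le2\eta$. Moreover, $z$ is a sum of two dependent vectors that are each distributed as $\sqrt2z$. Hence $\mathbb E|u'(X)-u(X)|\le5\eta$.

*Step 3: the whole segment.* In the last phase, let $w^\circ\le w$ be the density of the states that are unexceptional in Step 1. Split $\mathcal R$ into dyadic shells. In one shell, let $\bar u$ be the average of $w^\circ*\mathcal N(0,\varrho^2\Sigma)$, and let $\bar u'$ be the average of $w*\mathcal N(0,\varrho^2\Sigma')$. Thus $\bar u'$ is the density of $x+\varrho b$ for $\varrho$ uniform in the shell. By Steps 1 and 2, $\mathbb E(\bar u'-\bar u)_+\le d^{-c}m$.

Let $Q=(\bar u'+1/R)/(\bar u+1/R)$. The set $\{Q>2\}$ has $\bar u'$-mass at most $2d^{-c}m$. If $Q>8$ at some grid point $x+\varrho b$, then by (F1), $Q>2$ on a $1/(4L)$ fraction of the shell. By Markov's inequality this is rare.

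The expected number of grid points of the shell that lie in $\mathcal B_n$ and have $Q\le8$ is at most $8|\mathcal R|(10d^{-5}m+1/R)$. So, outside a rare event, no grid point of the segment lies in $\mathcal B_n$.

By (F2), $\psi$ then changes by at most $3^{n+1}\beta_ih_0$ between consecutive grid points. The piece from $x$ to $x+(\ell/d)b$ is controlled by the last call of the phase. Summing proves the claim with $\beta_{i+1}=(3L)^{n+2}\beta_i$. ∎

### 6.5 Proof of Proposition 6

*Reducing the failure probability.* Define $f_t$ as in Step 1, now with $h_t=s/L^t$ and threshold $3^t\beta_{i_*}s$. To pass from $t$ to $t+1$, apply Lemma 15 at scale $h_{t+1}$ to the search whose root passes with probability $f_t(X)$. Here $m=\mathbb Ef_t$.

By (F2) and (S), $\mathbb Ef_{t+1}\le20\,\mathbb Ef_tf_{t+1}$ up to a negligible term. So $\mathbb Ef_t$ drops by a factor $d^{-c}$ while it exceeds $d^{-C_0}$, and otherwise grows by at most a constant factor. After $O(1)$ repetitions, which use fewer than $q$ rounds, $\mathbb Ef_t=O(d^{-C_0})$. Let $h$ be the final step size.

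By (H), $\psi(x)=\langle D_{z_0}\phi(x),\xi\rangle+O(d\Lambda_0s)$, and $\xi$ is independent of $(X,z_0,b)$. Hence, for some $a=\mathrm{poly}(d)$,
$$\Pr\big(|D_{z_0}D_{hb}\phi(X)|>ah\big)=O(d^{-C_0}).\tag{5}$$

*Approximate linearity.* Put $c_v(x)=D_{hv}\phi(x)/h$. Let $v$ be determined by the history, with $|v|_A\le1$. Then $c_v(x)=c_{b+v}(x)-c_b(x+hv)$, and the density of $b+v$ relative to $b$ has $L^2$ norm at most $\sqrt e$. By (5) and (S), $|D_{z_0}c_v(X)|\le2a$ except with probability $O(d^{-C_0/2})$.

Let $|v'|_A\le d$. Shifting $z_0$ by $hv'$ changes its law negligibly, and $c_{v+v'}(X)=c_{v'}(X)+c_v(X+hv')$. Therefore
$$|c_{v+v'}(X)-c_v(X)-c_{v'}(X)|\le4a\tag{6}$$
except with probability $O(d^{-C_0/2})$.

Let $v_1,\dots,v_d$ be the columns of the inverse transposed Cholesky factor of $A$, taken in the original coordinates. They are orthonormal for $|\cdot|_A$. Define the matrix $\widehat H(X)$ by $\widehat H(X)v_l=c_{v_l}(X)$. It can be computed without $T$.

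By (6), $|c_{2^{-j}v_l}-2^{-j}c_{v_l}|\le4a$ for $j\le k$. Expand the coordinates of $v$ to $k$ binary digits, and bound the remainder by (H). With $O(dk)$ uses of (6) we get
$$|\widehat H(X)v-c_v(X)|\le d^2a\qquad\text{for each fixed }v\text{ with }|v|_A\le1.$$

Apply this to $v=e_l/\sqrt{\lambda_l}$, where $(\lambda_l,e_l)$ are the orthonormal eigenpairs of $A$. Define $\widetilde F$ by
$$\widetilde F(x)e_l=\int_0^1F\big(x+the_l/\sqrt{\lambda_l}\big)e_l\,dt.$$
By (H), except with probability $d^{3-C_0/2}$,
$$|(\widehat H(X)-\widetilde F(X))v|\le d^3a\,|v|_A\qquad\text{for all }v.\tag{7}$$

*Averaging.* Take $d^{C_1}$ pairwise independent samples of $(j,\theta_0,\dots,\theta_{q+1})$, generated from a stored seed. The sample mean of $\widetilde F(X)$ is within $d^{-206}$ of $\bar H$ with probability $1-d^{-4}$, by three comparisons.

1. Since $\|\widetilde F\|_F\le\Lambda$, Chebyshev's inequality compares the sample mean with the mean over $j$ and the $\theta_t$. This fixes $C_1$.
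2. Lemma 2, applied to $\Xi_{q+1}$ and $\widetilde F-F$, replaces $\widetilde F$ by $F$ with negligible error.
3. Lemma 2, applied to $Z_j$ and $F-\nabla^2g_r$, replaces $F$ by $\nabla^2g_r$. Indeed, $|G-g_r|\le2r\sqrt d$, so by Lemma 11 the smoothed difference has mean square at most $Cd^3r^2/\tau^4$. The offset $X-Y_j\theta_0$ is independent of $Z_j$ and has a negligible effect.

Now set $C_0=2C_1+20$, so that (7) holds at all samples with probability $1-d^{-7}$. Let $\widehat A$ be the symmetric part of the sample mean of $\widehat H(X)$, plus $d^{212}a^2A$. By Theorem 7, (7) and
$$d^3a\,|v|\,|v|_A\le d^{-206}|v|^2+d^{212}a^2|v|_A^2,$$
we have $d^{-205}I\preceq\widehat A\preceq\mathrm{poly}(d)\,I$ in the coordinates of the frame.

*Precision and resources.* All scales exceed $2^{-O(qk)}$. We evaluate $G$ at points rounded to $O(qk)$ bits, by minimizing in $k$ variables, and we evaluate $\phi$ by finite differences on a much finer scale than $s$. By (H), the errors are negligible compared with every threshold above, outside a negligible event. Generating the random inputs to $O(qk)$ bits reproduces the rounded ideal points outside a negligible event, since those points have Gaussian components. Tests and pointers use the computed values, which are fixed functions of the rounded points. Doubling the thresholds absorbs the errors.

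We store $O(q)$ matrices with at most $q$ columns, $O(d\log d)$ pointers of $\mathrm{poly}(q)$ bits each, and one seed. This is small memory. There are at most $q$ rounds, and each runs $\mathrm{poly}(d)$ searches with $O(d^5)$ tests per search. All linear algebra is done by Lemma 4, at absolute nesting depth. So the number of queries is $\mathrm{poly}(d)$. Only the number of rounds, the depth of the searches and the precision depend on $K$ and $\alpha$. ∎

## 7. Discussions and Comparisons

**Comparison with RSG.** Let $f$ be $G_0$-Lipschitz and satisfy $f(w)-f_*\ge\kappa\,\mathrm{dist}(w,\Omega_*)$, where $\Omega_*$ is the optimal set. Polyhedral problems have this property. RSG needs $O(G_0^2/\kappa^2)$ iterations to halve the error. Theorem 1 removes this factor whenever it is polynomial in $d$.

**Corollary 16.** *Let $f$ be as above on $\mathbb R^d$, with $8G_0/\kappa\le d^K$ and $\mathrm{dist}(w_0,\Omega_*)\le R_0$. With probability $2/3$, we can reach distance $2^{-n}R_0$ from $\Omega_*$ using $O(d^Cn\log(n+1))$ evaluations. The memory is $d^{1+\alpha}+O(dn)$ bits, apart from the description of $w_0$ and $f(w_0)$.*

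*Proof.* Suppose $\mathrm{dist}(w,\Omega_*)\le R$. Apply Theorem 1 to $x\mapsto(f(w+Rx)-y)/(2G_0R)$, where $y$ approximates $f(w)$. The result is within $R/4$ of $\Omega_*$, and within $R/2$ after rounding. Keep the best of $O(\log(n+1))$ runs, and restart. ∎

**Corollary 17.** *An integer-valued submodular function on $d$ elements, bounded by $d^K$ in absolute value, can be minimized with probability $2/3$ using $d^{C+1}$ evaluations and $d^{1+\alpha}$ bits.*

*Proof.* Add $2d^K$ times the $\ell_1$ distance from $[0,1]^d$ to the Lovász extension. Rescale, and apply Theorem 1 with $K+2$ to get additive error below 1. Clip the result to the cube and return its best level set. ∎

**Comparison with lower bounds.** Theorem 1 is consistent with the known tradeoffs for optimization, which are all below $d^2$ queries. It shows that, for randomized algorithms, no lower bound at inverse-polynomial accuracy can exceed one fixed polynomial once $d^{1+\alpha}$ bits are allowed.

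For feasibility, Blanchard (2024) showed that randomized algorithms with $d^{1+\alpha}$ bits, $\alpha<1/4$, need $d^{-2\alpha}\epsilon^{-2(1-4\alpha)+o(1)}$ queries. So, under memory constraints, optimization is easier than feasibility by an arbitrarily large polynomial factor. Our proof uses two things that a separation oracle lacks: answers can be replayed, and mixed differences of a function commute.

## 8. Conclusion

A restarted method with almost linear memory minimizes every bounded convex function to any inverse-polynomial accuracy with one fixed polynomial number of evaluations. It needs neither smoothness nor an error bound. The exponent is far too large for practical use, so we report no experiments. We leave open deterministic algorithms, memory $d\,\mathrm{polylog}\,d$, accuracies far below inverse-polynomial, and the best exponent.

## Appendix A. Results Used in the Proofs

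**Proposition A.1.** A density proportional to $e^{-\mathcal U}$ with $\nabla^2\mathcal U\succ0$ has covariance at most $\mathbb E(\nabla^2\mathcal U)^{-1}$ (Brascamp and Lieb, 1976). Marginals of log-concave functions are log-concave (Prékopa). The mean of an even log-concave function under $\mathcal N(0,\Sigma)$ is nonincreasing in $\Sigma$ (Anderson). A polynomial of degree less than $k$ is bounded on an interval by $Ck^2$ times its mean absolute value there (Nikolskii).

**Proposition A.2.** If $\nabla^2\mathcal U\succeq I$, the spectral gap satisfies $\lambda_1\ge\|\mathrm{Cov}\|^{-1/2}\ge1$ (Klartag, 2023, Theorem 1.3). If $\mathcal U$ and $h$ are also even, then $\operatorname{Var}h\le\mathbb E|\nabla h|^2/(1+\lambda_1)$.

The second statement is the argument of Cordero-Erausquin et al. (2004). Solve $\langle\nabla\mathcal U,\nabla u\rangle-\Delta u=h-\mathbb Eh$ with $u$ even. Bochner's formula and the Poincaré inequality for the odd field $\nabla u$ give $\operatorname{Var}h\ge(1+\lambda_1)\mathbb E|\nabla u|^2$. Also $\operatorname{Var}h=\mathbb E\langle\nabla h,\nabla u\rangle$, and Cauchy–Schwarz finishes the argument.

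**Proposition A.3** (Nelson, 1973). If Gaussian vectors $\xi,\xi'$ have independent coordinate pairs with correlations at most $\rho$ in absolute value, then $\mathbb Eh(\xi)h(\xi')\le\|h\|_{1+\rho}^2$.

**Proposition A.4** (Dalalyan, 2017). Let $mI\preceq\nabla^2\mathcal U\preceq MI$ on $\mathbb R^p$, and let $h\le1/M$. One step $x\mapsto x-h\nabla\mathcal U(x)+\sqrt{2h}\,\xi$ takes a law at Wasserstein distance $D$ from $e^{-\mathcal U}$ to one at distance at most $(1-mh)D+2Mh^{3/2}\sqrt p$. By the triangle inequality, a gradient error of root mean square $\eta$ adds at most $h\eta$.

**Proposition A.5** (Nisan, 1992). Read-once branching programs with $S$ bits of state and length $n\le2^S$ are fooled, with error $2^{-S}$, by a generator whose seed and workspace have $O(S\log n)$ bits.

**Proposition A.6** (Kannan et al., 1995). A convex body in $\mathbb R^d$ with centroid $z$ and covariance $\Sigma$ contains $z+\Sigma^{1/2}\Omega$ and is contained in $z+(d+1)\Sigma^{1/2}\Omega$.

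**Proposition A.7** (Grötschel et al., 1988). The minimum of a Lipschitz convex function over a ball in $\mathbb R^k$ can be computed to $B$ bits from approximate values in time $\mathrm{poly}(k,B)$, provided the radius and the Lipschitz constant are at most $2^B$.
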